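# Universal dynamics near cycles without dominated splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ovsyannikov showed that certain three-dimensional heteroclinic cycles are accumulated by diffeomorphisms with a discrete Lorenz attractor. We prove a stronger conclusion, in every dimension, under a hypothesis that is necessary and sufficient. A cycle of saddles of equal index generates locally generic $C^r$-universal dynamics of full dimension if and only if it has no dominated splitting and neither contracts nor expands volume. In particular, Ovsyannikov's cycles lie in the closure of open sets in which generic diffeomorphisms have infinitely many discrete Lorenz attractors.

## 1. Results

Let $M$ be a closed manifold of dimension $d\ge2$, and let $2\le r\le\infty$.

A *saddle* is a hyperbolic periodic orbit with unstable dimension $u$, where $0<u<d$. We order its multipliers by $|\Lambda_1|\ge\dots\ge|\Lambda_d|$ and put $J=|\Lambda_1\cdots\Lambda_d|$. A *connection* from $O$ to $O'$ is a non-periodic orbit in $W^u(O)\cap W^s(O')$. A *cycle* is a union of saddles $O_1,\dots,O_l$ with the same $u$, and of distinct connections from $O_j$ to $O_{j+1}$ ($j \bmod l$). Saddles may repeat, and $l=1$ is allowed.

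A *periodic spot* of $g$ is a ball on which some $g^k$ is the identity and whose images under $g^0,\dots,g^{k-1}$ are disjoint.

Let $\mathbb B\subset\mathbb R^d$ be the closed unit ball, and let $\mathcal E$ be the space of orientation-preserving $C^r$ embeddings $\mathbb B\to\mathbb R^d$. Suppose that $\psi:\mathbb R^d\to M$ is a smooth embedding, that $g^k\psi(\mathbb B)\subset\psi(\mathbb R^d)$, and that the sets $g^j\psi(\mathbb B)$, $0\le j<k$, are disjoint. Then $\psi^{-1}g^k\psi|_{\mathbb B}$ is a *renormalized iterate* of $g$. The union of those sets is its *track*.

We call $g$ *universal in $U$* if, for every nonempty open $\mathcal W\subset\mathcal E$ and every $l$, it has $l$ renormalized iterates in $\mathcal W$ with disjoint tracks contained in $U$. This implies $C^r$-universality in the sense of Turaev [T].

**Theorem.** *For a cycle $K$ of $f\in\mathrm{Diff}^r(M)$, the following are equivalent.*

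* **(a)** *$K$ has no dominated splitting, and $\min_jJ(O_j)\le1\le\max_jJ(O_j)$.*
* **(b)** *For every open $U\supset K$, the map $f$ is a $C^r$ limit of $C^\infty$ diffeomorphisms with a periodic spot whose orbit lies in $U$.*
* **(c)** *For every open $U\supset K$, the map $f$ lies in the closure of an open set $\mathcal U\subset\mathrm{Diff}^r(M)$ in which a residual set of maps is universal in $U$.*

**Corollary 1.** *Let $d=3$ and $r\ge3$, and let $K$ satisfy (a). Then generic maps in $\mathcal U$ have in $U$, simultaneously, infinitely many discrete Lorenz attractors, infinitely many discrete Lorenz repellers and infinitely many Smale–Williams solenoids. Condition (a) holds for all cycles of [O1] and [O2], and for their inverses.*

**Corollary 2.** *For every $k\ge1$, a Baire-generic $C^r$ family $(f_\mu)$, parametrized by a closed $k$-ball, has the following property. There is an open set $\Omega$ of parameters such that $f_\mu$ is universal in $M$ for a residual set of $\mu\in\Omega$, and $\overline\Omega$ contains every $\mu$ for which $f_\mu$ has a cycle satisfying (a).*

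### Previous results and what is new

Ovsyannikov [O1] considers three-dimensional cycles with two saddles, $J(O_1)<1<J(O_2)$, a quadratic tangency and a non-simple connection. In general three-parameter unfoldings he finds domains with a discrete Lorenz attractor. The paper [O2] extends this to a longer list of three-dimensional cycles, using a numerical lemma when $u=2$. For cycles with a saddle-focus, infinitely many coexisting Lorenz-like attractors were obtained in [GST].

Locally generic universal dynamics was known in the following cases.

* In the $C^1$ topology (Bonatti–Díaz [BD]).
* In $C^r$ for $d=2$ (Turaev [T]).
* In $C^r$ for any $d$, but only for dynamics of dimension one or two, and less than $d$ (Mints [M], Mints–Turaev [MT]). These papers also treat non-invertible limits and analytic maps, which we do not.
* Within the reversible or symplectic classes, near elliptic orbits ([GT]; see [MT, §1.3]).

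To my knowledge, the Theorem gives the first $C^r$-open sets, for $r\ge2$ and $d\ge3$, in which full-dimensional universality is generic with no geometric structure imposed. For cycles, it proves the "guiding principle" of [T, §1]: without partial or volume hyperbolicity, every dynamics should appear. Nothing is assumed about the index, the number of saddles, resonances, or the order of the tangencies.

Corollary 2 applies to Baire-generic unfoldings of the cycles of [O1]. I do not claim its conclusion for every general unfolding.

### Results used

Besides textbook material, we use the following.

**(S)** (Sternberg [S].) A $C^\infty$ diffeomorphism is $C^\infty$ linearizable near a hyperbolic fixed point without resonances.

**(T)** (Turaev [T], Theorem 1 and the paragraph following it.) Let $d\ge2$ and $r<\infty$, and let $F\in\mathcal E$. For any ball $D\subset\mathbb R^d$ there are diffeomorphisms supported in $D$ and arbitrarily $C^r$-close to the identity that have a renormalized iterate arbitrarily $C^r$-close to $F$, with track in $D$. By smoothing, the diffeomorphism and $\psi$ may be taken $C^\infty$, so the statement also holds for $r=\infty$.

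**(N)** (Newhouse's theorem [N], in higher dimension [GTS1]; see also [PV], [R], and [MT, Proposition 1.1].) If a saddle $P$ of a $C^r$ diffeomorphism, $2\le r\le\infty$, has a homoclinic tangency, then arbitrarily $C^r$-close to it there is an open set in which maps with a homoclinic tangency of the continuation of $P$ are dense.

**(L)** ([GOST], [GGOT], [CTZ].) For some parameters with $B>0$, the map $(x,y,z)\mapsto(y,z,M_1+Bx+M_2y-z^2)$ has a discrete Lorenz attractor that persists under small smooth perturbations. This is the input used in [O1]. We need it only for Corollary 1.

Several ideas are borrowed. Periodic spots and compositions of Hénon-like return maps come from [T] and [GTS2]. Permuting eigendirections along connections comes from [BDP]. Step 2 of §3 is in the spirit of [BV], and Step 5 is a moduli argument as in [GTS2]. The main new step is §4. It makes a whole jet of a return map equal to the identity, without using tangencies of high order.

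## 2. Connections

### 2.1. Degeneracies

Put $E_i=\langle e_1,\dots,e_i\rangle$ and $E_i'=\langle e_{i+1},\dots,e_d\rangle$. Let $\Delta_i(A)$ be the leading $i\times i$ minor of a matrix $A$.

An index $i\in\{1,\dots,d-1\}$ is a *gap* of $O$ if $|\Lambda_i|>|\Lambda_{i+1}|$. In that case the sum of the generalized eigenspaces of $\Lambda_1,\dots,\Lambda_i$ extends uniquely to a continuous invariant field $F_i^-$ of $i$-planes along $W^u(O)$. The sum of the others extends uniquely to a continuous invariant field $F_i^+$ along $W^s(O)$. By the usual cone argument, on the local manifolds these fields depend continuously on the map in the $C^1$ topology.

Let $i$ be a gap at both ends of a connection. The connection is *$i$-degenerate* if $F_i^-\cap F_i^+\ne0$ along it. Thus $u$-degenerate means non-transverse. A family of saddles and connections *blocks* $i$ if $i$ fails to be a gap of one of its saddles, or if one of its connections is $i$-degenerate.

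Suppose a cycle does not block $i$. Along each connection, transversality makes $F_i^-$ and $F_i^+$ converge to the corresponding eigenspaces at both ends. So $F_i^-\oplus F_i^+$ is a continuous invariant splitting over the cycle. It is dominated, because every orbit spends a bounded time away from the saddles. Hence (a) implies

**(a′)** *$K$ blocks every index, and $\min_jJ(O_j)\le1\le\max_jJ(O_j)$.*

We will prove (a′) ⇒ (b) ⇒ (c) ⇒ (a).

### 2.2. Conventions on perturbations

All orbits considered lie in $U$. Two saddles are *related* if there are transverse connections in $U$ between them in both directions. This relation is transitive and persists under small perturbations. Related saddles are joined by infinitely many transverse connections. A periodic orbit that closely follows a closed chain of transverse connections is related to the saddles of that chain.

At each stage we keep a finite list of saddles and connections. Around one point of each saddle we choose a small box, in which we consider the return map. On each connection we choose points $z^-\in W^u_{loc}$ and $z^+\in W^s_{loc}$ inside the boxes. Between them we choose a *marked point*, outside the boxes and their images over one period.

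The *transition* $T$ is the iterate taking a neighbourhood of $z^-$ to a neighbourhood of $z^+$. The *matrix* of the connection is $A=DT(z^-)$, written in bases such that $F_i^-(z^-)=E_i$ and $F_i^+(z^+)=E_i'$ for all gaps. The connection is $i$-degenerate exactly when $\Delta_i(A)=0$.

**(P1)** A marked point is isolated in the union of the listed orbits. So any small change of $T$ near $z^-$ is realized by a small perturbation near the marked point, which does not affect the other listed orbits.

**(P2)** After any sufficiently small perturbation, a further small perturbation restores the listed connections with their degeneracies. Indeed, take points near $z^\pm$ on the new local manifolds, with adapted bases near the old ones. By (P1), send the first point to the second with the old matrix.

By (P2) we may assume that $f$ is $C^\infty$, with the original derivatives at the saddles. We may also change these derivatives slightly. All later perturbations in §§2–4 are arbitrarily $C^\infty$-small, and they preserve the listed orbits not being used.

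A saddle is *normalized* if its return map, in some chart, is linear of the form
$$L=\mathrm{diag}(\lambda_1C_1,\lambda_2C_2,\dots),\qquad \lambda_1>\lambda_2>\dots>0.$$
Here each $C_j$ is an orthogonal sum of plane rotations, at most one block $(1)$ and at most one block $(-1)$. All the rotation angles, together with $2\pi$, must be rationally independent.

Any saddle can be normalized without changing its set of gaps. In the real Jordan form, group equal real eigenvalues in pairs. Perturb each $2\times2$ diagonal block, keeping its determinant, so that its eigenvalues are nonreal with generic arguments. Then make the $\log\lambda_j$ rationally independent and apply (S).

A saddle is *simple* if every index is a gap.

### 2.3. Four lemmas

By the Bruhat decomposition, every invertible matrix can be written $A=n^-mn^+$, with $n^-$ lower unitriangular, $n^+$ upper unitriangular and $m$ monomial. The permutation $w$ defined by $me_j\in\mathbb Re_{w(j)}$ is the *type* of $A$. Since $\Delta_i(A)=\Delta_i(m)$, this minor vanishes exactly when $w$ does not preserve $\{1,\dots,i\}$. Let $s_i$ be the transposition $(i,i+1)$.

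**Lemma 1.** *If $\Delta_i(A)=0$ for all $i\in I$, then $A$ is a limit of matrices whose type is a product of the $s_i$, $i\in I$, each taken once, in some order.*

*Proof.* Every $s_i$, $i\in I$, occurs in a reduced word for the type $w$. Keep one occurrence of each and delete all other letters. The resulting permutation is below $w$ in the Bruhat order. It is therefore reached from $w$ by steps $v\to v\cdot(a\,b)$ with $a<b$ and $v(a)>v(b)$ [BB, Ch. 2]. Such a step is realized by inserting an arbitrarily small nonzero entry at position $(v(b),a)$ of the monomial factor. ∎

**Lemma 2 (gluing).** *Let $\Gamma_1,\dots,\Gamma_l$ be an open or closed chain of distinct connections between normalized saddles. Let $L_j$ be the matrix of the saddle between $\Gamma_j$ and $\Gamma_{j+1}$. Write $A_j=n_j^-m_jn_j^+$, with $m_j$ arbitrary and $n_j^\pm$ unitriangular as above. Assume that $n_j^-$ and $n_{j+1}^+$ have identity diagonal blocks with respect to the blocks of $L_j$. Put*
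$$\hat T_j(z)=(n_j^-)^{-1}\big[T_j(z_j^-+(n_j^+)^{-1}z)-z_j^+\big],$$
*so that $D\hat T_j(0)=m_j$. For large integers $k_j$ and matrices $\beta_j$ near the identity, there is a perturbation, tending to zero as $k_j\to\infty$ and $\beta_j\to\mathrm{Id}$, that creates:*

* *for a closed chain, a periodic orbit whose first-return germ is affinely conjugate to $L_l^{k_l}\hat T_l\beta_l\cdots L_1^{k_1}\hat T_1\beta_1$;*
* *for an open chain, a connection with matrix $n_l^-\,m_l\beta_l\,L_{l-1}^{k_{l-1}}\cdots L_1^{k_1}m_1\beta_1\,n_1^+$.*

*The same holds if the saddle matrices are simultaneously replaced by nearby matrices with the same block structure.*

*Proof.* Write $L=L_j$ and $k=k_j$, and set
$$q_j^+=z_j^++L^{-k}z_{j+1}^-,\qquad q_{j+1}^-=L^kq_j^+,$$
$$\alpha_j^+=L^{-k}(n_{j+1}^+)^{-1}L^k,\qquad \alpha_{j+1}^-=(n_{j+1}^+)^{-1}L^k(n_j^-)^{-1}L^{-k}n_{j+1}^+ .$$
At the two ends of an open chain take $q=z$ and $\alpha=\mathrm{Id}$. The blocks of $L$ have decreasing moduli, so $q^\pm\to z^\pm$ and $\alpha^\pm\to\mathrm{Id}$. Moreover,
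$$n_{j+1}^+\alpha_{j+1}^-L^k\alpha_j^+n_j^-=L^k.$$
Using (P1), replace $T_j$ by the nearby map
$$z\mapsto q_j^++\alpha_j^+n_j^-\hat T_j\big(\beta_jn_j^+\alpha_j^-(z-q_j^-)\big).$$
The points $q_j^\pm$ now lie on one orbit, and composing the maps gives the formulas.

The limits above are uniform for nearby block-diagonal $L$. For the last assertion, first change the map near the boxes, and then prescribe the transitions in the same way. ∎

**Lemma 3.** *Let $\Gamma$ be a quadratic tangency whose type is a product of distinct $s_i$, including $s_u$. Consider an open chain in which every connection is either $\Gamma$ or transverse; repetitions are allowed. Then one of the following holds.*

* **(A)** *A small perturbation makes $\Gamma$ transverse, keeps its other degeneracies, and creates a new non-transverse connection between the ends of the chain.*
* **(B)** *The map already has connections that follow the chain arbitrarily closely, with passage times near the intermediate saddles tending to infinity.*

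For such a type the tangency has corank one. So it can always be made quadratic without changing its matrix.

*Proof.* Write the matrix of $\Gamma$ as a product of $n^-$, a diagonal matrix, the permutation matrices $s_i$, and $n^+$. Add $\mu$ to the $(u,u)$ entry of the factor $s_u$. Realize this by a family $f_\mu$ that keeps $T(z^-)=z^+$. For $\mu\ne0$ we have $\Delta_u\ne0$. For every other letter $s_i$ we still have $\Delta_i=0$, since the remaining middle factors preserve both $E_i$ and $E_i'$.

For each entry of the chain, choose a small closed ball $V_j$ around $z_j^-$. We require that, for $\mu=0$, it contains no other point of $W^u_{loc}\cap T_j^{-1}W^s_{loc}$. Let $Z_k(\mu)$ be the set of orbit segments that:

* start in $W^u_{loc}\cap V_1$;
* after each $T_j$ except the last, make $k$ returns in the closed box and arrive in $V_{j+1}$;
* after the last transition, lie in $W^s_{loc}$.

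These conditions are closed in the segment and in $\mu$. As $k\to\infty$ and $\mu\to0$, the points in $V_j$ converge to $z_j^-$. So for small $\mu$ and large $k$, the segments avoid the boundaries of the balls and boxes.

If $Z_k(0)\neq\emptyset$ for infinitely many $k$, then (B) holds. Otherwise fix a small $\mu_0>0$. For large $k$ the inclination lemma gives $Z_k(\mu_0)\ne\emptyset$, while $Z_k(0)=\emptyset$. Let $\mu_*\in(0,\mu_0]$ be the least parameter with $Z_k(\mu_*)\ne\emptyset$. The corresponding connection is non-transverse, since otherwise it would persist for smaller $\mu$. This is (A). ∎

**Lemma 4.** *Let $O$ be related to a simple normalized saddle $P$, and let $N\ge1$. A small perturbation creates, for every index $i$ that is not a gap of $O$, $N$ homoclinic orbits of $P$ of type $s_i$.*

*Proof.* Normalize $O$. Consider a block $\lambda C$ of size $b\ge2$, in positions $a+1,\dots,a+b$. The closure $\mathbb T$ of the powers of $C$ contains all rotations of each rotation plane. It also contains the reflection of the $(-1)$-line, if there is one.

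*Claim.* Let $X,Y$ be $b\times b$ matrices with all minors nonzero. Then there are $0<j<b$, $R\in\mathbb T$ and $\tau\ge0$ such that
$$\Delta_j(YRe^{\tau\Pi}X)=0 .$$
Here $\Pi$ is the orthogonal projection onto some $j$-dimensional $C$-invariant subspace, except that $\Pi=0$ if $C$ is a single rotation.

Suppose first that $C$ consists of one plane and at most one line. As $R$ runs through the rotations of the plane, the loop $YRX$ is not contractible in $GL_b(\mathbb R)$. By the LDU decomposition, the set where all leading minors are nonzero has contractible components. So some $\Delta_j$ vanishes on the loop, and we take $\tau=0$. When $b=3$, invariant subspaces exist for both $j=1$ and $j=2$.

In all other cases $C$ has two invariant lines ($j=1$) or two rotation planes ($j=2$). Call them $V_1,V_2$, with projections $\Pi_1,\Pi_2$; if $j=1$, let $V_1$ be the $(-1)$-line. Let $\mathbb T_1\subset\mathbb T$ be the subgroup acting only on $V_1$. For $\iota=1,2$, regard the leading $j\times j$ corner of $e^{-\tau}YRe^{\tau\Pi_\iota}X$ as a function of $R\in\mathbb T_1$. The two functions agree at $\tau=0$. As $\tau\to\infty$, the first tends to $Y_1(R|_{V_1})X_1$ with $X_1,Y_1$ invertible, and the second tends to an invertible constant. These two maps $\mathbb T_1\to GL_j(\mathbb R)$ are not homotopic. So one of the corners is singular for some finite $\tau$. This proves the Claim.

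Now take many disjoint chains $P\to O\to P$ of transverse connections with generic matrices. Factor these matrices with middle factors that are block diagonal for $O$. Let $X,Y$ be the blocks of the two middle factors corresponding to $C$. By the pigeonhole principle, $N$ of the chains have the same $(j,\Pi)$ in the Claim.

Replace $C$ by $C_\varepsilon=Ce^{\varepsilon\Pi}$ and let $\varepsilon\downarrow0$. The powers of $C$ visit each nonempty open subset of $\mathbb T$ with bounded gaps. So for each of the $N$ chains we can choose $k\to\infty$ with $k\varepsilon\to\tau$ and $C^k\to R$. Apply Lemma 2, taking $\beta_1$ equal to $X^{-1}C_\varepsilon^{-k}Re^{\tau\Pi}X\to\mathrm{Id}$ on this block and to the identity elsewhere. The corresponding block of the product is exactly $\lambda^kYRe^{\tau\Pi}X$. We obtain $N$ homoclinic orbits with $\Delta_{a+j}=0$, and Lemma 1 gives them type $s_{a+j}$.

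If $C$ is a single rotation, this block is finished. Otherwise $a+j$ is the only new gap of $O$, and after reordering coordinates $O$ is again normalized. Continue with the smaller blocks, using a smaller box and new connections. ∎

## 3. From one cycle to many degenerate orbits

**Proposition A.** *Assume (a′), and let $N\ge1$. Arbitrarily $C^r$-close to $f$ there is a $C^\infty$ diffeomorphism that has the following in $U$.*

* **(A1)** *Related simple saddles $P_0,\dots,P_d$ with $J(P_0)<1<J(P_1)$, such that the numbers $\log|\Lambda_i(P_j)|$ are algebraically independent.*
* **(A2)** *For each $i=1,\dots,d-1$, $N$ homoclinic orbits of $P_0$ of type $s_i$.*
* **(A3)** *For each $i\ne u$, a saddle related to $P_0$ whose multipliers $\Lambda_i,\Lambda_{i+1}$ are nonreal conjugates, and which has no other multiplier of that modulus.*

*Proof.*

**Step 1: relating the saddles.** Assign each index that is a gap of all the $O_j$ to one connection that is degenerate for it. By Lemma 1, make the type of each connection a product of the letters assigned to it. Exactly one connection $\Gamma$ is now non-transverse. Make it quadratic.

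Apply Lemma 3 to the chain that starts with $\Gamma$, goes round the cycle, and ends with $\Gamma$ again. In case (A), the cycle becomes transverse and the new connection blocks $u$. In case (B), there is a new connection with the same ends as $\Gamma$, and we make it transverse by (P1). In both cases the $O_j$ are related. Together with finitely many connections between them, they still block every index.

**Step 2: simple saddles.** We first arrange that the related saddles include one with $J<1$ and one with $J>1$. If the $O_j$ do not already provide these, then some $J(O_j)=1$. Take another related saddle and make its Jacobian different from $1$. Then move $J(O_j)$ to the other side of $1$. Do both by multiplying the derivatives by scalars, so that the gaps do not change.

Periodic orbits that stay long near these two saddles give infinitely many related saddles of each kind. Choose distinct related saddles $Q_0,\dots,Q_d$, different from the $O_j$, with $J(Q_0)<1<J(Q_1)$. Perturb and normalize them so that each block is a line or a single rotation.

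For each $Q_j$, take a transverse homoclinic orbit with generic matrix $n^-mn^+$, where $m$ is block diagonal. Each $2\times2$ block of $m$ has distinct singular values. Multiplied by a suitable rotation it becomes symmetric, and so has real eigenvalues of distinct moduli. By the independence of the angles, there are arbitrarily large $k$ for which all eigenvalues of $L^km$ have distinct moduli.

Lemma 2 now gives related simple saddles $P_j$ with $J(P_0)<1<J(P_1)$. Perturb their multipliers to obtain (A1), and linearize them by (S). Write $P=P_0$. From now on, $L$ and $\Lambda_i$ refer to $P$.

**Step 3: moving the degeneracies to $P$.** Normalize the $O_j$, using (P2). Extend each listed degenerate connection $O\to O'$, with matrix $A$, to a chain $P\to O\to O'\to P$ by adding generic transverse connections. Factor the matrices of the added connections with middle factors block diagonal for $O$ and $O'$ respectively. Use the trivial factorization of $A$.

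Lemma 2 gives a homoclinic orbit of $P$ with matrix $n^-D'ADn^+$, where $D$ and $D'$ are block diagonal for $O$ and $O'$. This orbit has all the degeneracies of the original connection. Then apply Lemma 4 to the $O_j$. Now, for every $i$, some homoclinic orbit of $P$ is $i$-degenerate.

**Step 4: separating the degeneracies.** Suppose that one homoclinic orbit $\Gamma$ is responsible for a set $I$ of at least two indices. We transfer one of them to a new orbit.

By Lemma 1, the type $w$ of $\Gamma$ may be taken to be a product of the $s_i$, $i\in I$. If $u\in I$, make $\Gamma$ quadratic. The first or the last letter of $w$ is some $s_i$ with $i\ne u$. Passing to $f^{-1}$ reverses the word, so we may assume $w=s_iw'$.

Take a homoclinic orbit $\Gamma_0$ with no degeneracy, and consider the chain $(\Gamma_0,\Gamma)$. If $u\in I$ and (A) of Lemma 3 holds, the index $u$ has been transferred. Otherwise, by (B) or by the inclination lemma, there are homoclinic orbits following this chain with passage times $k\to\infty$. They pass through points $z_k\to z^-$ with $T(z_k)\in W^s_{loc}$. Since $\Gamma_0$ is not $i$-degenerate, their planes $F_i^-(z_k)$ converge to $E_i$.

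Let $R_\theta$ be the rotation of the plane $\langle e_i,e_{i+1}\rangle$ by the angle $\theta$. Replace $T$ by $z^++R_\theta(T-z^+)$. The rotation preserves $E_j'$ for all $j\ne i$, and in particular it preserves $W^s_{loc}$. So both orbits remain homoclinic, and $\Gamma$ keeps its degeneracies in $I\setminus\{i\}$.

Since $AE_i=n^-\langle e_1,\dots,e_{i-1},e_{i+1}\rangle$, the minor $\Delta_i(R_\theta A)$ is a nonzero multiple of $\sin\theta$. By the intermediate value theorem there are $\theta_k\to0$ such that $R_{\theta_k}DT(z_k)F_i^-(z_k)$ meets $E_i'$ nontrivially. The new orbit is then $i$-degenerate.

Repeating this and using Lemma 1, we obtain one homoclinic orbit of each type $s_i$.

**Step 5: duplicating a tangency.** Let $\Gamma$ have type $s_u$, and make it quadratic. Write $z=(y,x)\in E_u\times E_u'$, with $z^-=(y^-,0)$ and $z^+=(0,x^+)$. The covector $\xi=e_u^*\circ(n^-)^{-1}$ annihilates $AE_u+E_u'$. It satisfies
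$$\xi(e_u)=1,\qquad c:=\xi(Ae_{u+1})=m_{u,u+1}\ne0.$$

Let $\varphi(y)$ and $\psi(x)$ be $C^2$-small functions defined near $y^-$ and $x^+$. The tangency is quadratic, so the implicit function theorem gives a small number $\mu(\varphi,\psi)$ such that $T+\mu e_u$ maps the graph $x=\varphi(y)$ to a disc tangent to the graph $y=\psi(x)$. This number depends continuously on $(\varphi,\psi)$. Applying $\xi$ to the equation of intersection gives
$$\mu(\varphi,\psi)=\xi(\psi(x^+),0)-\xi A(0,\varphi(y^-))+O\big(\|\varphi\|_{C^2}^2+\|\psi\|_{C^2}^2\big).$$

Take two transverse homoclinic orbits. Let $a$ be the $(u+1)$-th coordinate of the point $z^+$ of the first, and let $b$ be the $u$-th coordinate of the point $z^-$ of the second. By (P1), we may assume $a,b\ne0$ and vary $a$ in a small interval. Iterating pieces of $W^u(P)$ and $W^s(P)$ through these points by $L^j$ and $L^{-k}$ gives graphs
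$$\varphi_j=\Lambda_{u+1}^j\big(ae_{u+1}+o(1)\big),\qquad \psi_k=\Lambda_u^{-k}\big(be_u+o(1)\big).$$
The errors are small in $C^2$, uniformly in $a$.

The ratio $\log|\Lambda_u|/\log|\Lambda_{u+1}|$ is irrational. So there are even $j,k\to\infty$ such that $|ca\Lambda_{u+1}^j|/|b\Lambda_u^{-k}|\to1$ at the centre of the interval. The intermediate value theorem then gives a value of $a$ for which:

* $\mu(\varphi_j,0)=\mu(0,\psi_k)$, if $ca$ and $b$ have opposite signs;
* $\mu(\varphi_j,\psi_k)=0=\mu(0,0)$, if they have the same sign.

At this common value of $\mu$ there are two distinct tangent homoclinic orbits. Give both of them type $s_u$ by Lemma 1, and repeat as often as needed.

**Step 6: the indices $i\ne u$.** An orbit of type $s_i$ is transverse. Close it up by Lemma 2. This gives a saddle related to $P$ with derivative $L^km$. Two of its multipliers have the same modulus, of order $|\Lambda_i\Lambda_{i+1}|^{k/2}$, and for large $k$ they occupy positions $i$ and $i+1$. Lemma 4 now gives $N+3$ orbits of type $s_i$. This proves (A2), with three orbits to spare.

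Among the spare orbits choose two whose monomial factors have $2\times2$ blocks $\begin{pmatrix}0&b_j\\c_j&0\end{pmatrix}$, $j=1,2$, with determinants of the same sign. Glue them into a closed chain with equal passage times $k$. Use $\beta_j$ to put a small entry $t_j$ in the upper left corner of the block. The $2\times2$ block of the return derivative then has positive determinant and trace
$$\Lambda_i^{2k}t_1t_2+(\Lambda_i\Lambda_{i+1})^k(b_2c_1+b_1c_2).$$
The trace vanishes for suitable $t_1,t_2$ that tend to $0$ as $k\to\infty$. The two multipliers are then purely imaginary, with modulus of order $|\Lambda_i\Lambda_{i+1}|^k$. The others have moduli of order $|\Lambda_j|^{2k}$, $j\ne i,i+1$. This proves (A3). ∎

## 4. A return map with identity jet

**Proposition B.** *For every $\nu\ge2$ there is $N=N(\nu,d)$ with the following property. Every $C^\infty$ diffeomorphism satisfying (A1) and (A2) is a $C^\infty$ limit of maps having a periodic orbit in $U$ whose first-return map has the $\nu$-jet of the identity.*

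After rescaling, our return maps will converge to compositions of quadratic maps with constant Jacobian. The limit alone therefore cannot control the whole jet. We also record the first non-constant term of the logarithm of the Jacobian, divided by its small scale.

### 4.1. An extended jet group

Let $\mathcal J$ be the group of $\nu$-jets of local diffeomorphisms of $(\mathbb R^d,0)$. Let $\mathcal J_c$ be the closed subgroup defined by $\det DF(z)=\det DF(0)+O(|z|^\nu)$. Let $\mathcal F$ be the space of $(\nu-1)$-jets of functions vanishing at $0$. The product
$$(F,\phi)(F',\phi')=(F\circ F',\ \phi\circ F'+\phi')$$
makes $\mathcal J\times\mathcal F$ a Lie group, with identity $e$. Let $G$ be its subgroup $\mathcal J_c\times\mathcal F$. We identify a matrix $A$ with $(A,0)$. By the chain rule, for each $\eta>0$ the map
$$\Theta_\eta(F)=\Big(F,\ \eta^{-1}\log\frac{\det DF}{\det DF(0)}\Big)$$
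is a homomorphism $\mathcal J\to\mathcal J\times\mathcal F$.

Let $\rho_1,\dots,\rho_d$ be distinct real numbers, with largest $\rho_p$ and smallest $\rho_q$. Let $B$ be the triangular group of matrices with positive diagonal and with $b_{ij}=0$ whenever $\rho_i>\rho_j$. Put $S_a(z)=z+az_p^2e_q$. For a diagonal matrix $\delta$,
$$\delta^{-1}(S_a,\kappa z_p)\,\delta=\big(S_{a\delta_p^2/\delta_q},\ \kappa\delta_pz_p\big).\tag{1}$$
Call $h=(\omega S_{\pm1},\pm z_p)$ *standard* if $\omega$ is a signed permutation matrix whose permutation $w$ is a $d$-cycle. The two signs are independent.

**Lemma 5.** *For every standard $h$ there are $l$ and $b^0\in B^l$ such that the map*
$$\Psi:B^l\to G,\qquad \Psi(b)=hb_l\cdots hb_1,$$
*satisfies $\Psi(b^0)=e$ and is a submersion at $b^0$.*

*Proof.* Let $\Sigma$ be the semigroup generated by $BhB$. We first show that its closure $\overline\Sigma$ contains the identity component $G_0$ of $G$.

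By (1), $\Sigma$ contains $\omega\,(S_a,\kappa z_p)$ for all $a,\kappa$ with the given signs. Hence $\overline\Sigma$ contains $\omega$. Since $\omega$ has finite order, $\overline\Sigma$ also contains $\omega^{-1}$ and all the groups $\omega^jB\omega^{-j}$.

For $a\ne b$, the nonzero numbers $\rho_{w^j(a)}-\rho_{w^j(b)}$, $0\le j<d$, have sum zero, so one of them is negative. Thus every elementary matrix lies in some $\omega^jB\omega^{-j}$. It follows that $GL_d^+\subset\overline\Sigma$.

The semigroup $\overline\Sigma$ also contains $(S_a,0)$ and $(\mathrm{id},\kappa z_p)$ for $a,\kappa$ of the given signs. Applying (1) with $\delta_p=\delta_q=-1$ and all other entries $1$ gives the opposite signs. So $\overline\Sigma$ contains a closed subgroup whose Lie algebra $\mathfrak h$ contains $\mathfrak{gl}_d$, the field $z_p^2\partial_q$ and the function $z_p$.

The Lie algebra of $G$ is
$$\mathfrak g=\mathfrak{gl}_d\oplus V_2\oplus\dots\oplus V_\nu\oplus\mathcal F,$$
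where $V_j$ is the space of divergence-free homogeneous vector fields of degree $j$. Each $V_j$ is an irreducible $SL_d$-module: by Pieri's rule $\mathrm{Sym}^j(\mathbb R^{d*})\otimes\mathbb R^d$ has two irreducible summands, and $V_j$ is the kernel of the divergence. Hence $V_2\subset\mathfrak h$. Since $[z_1^2\partial_2,z_2^j\partial_1]\ne0$, induction gives $V_j\subset\mathfrak h$ for all $j\le\nu$. The bracket of $z_q^j\partial_p$ with the function $z_p$ is $\pm z_q^j$, and powers of linear forms span $\mathcal F$. So $\mathfrak h=\mathfrak g$ and $G_0\subset\overline\Sigma$.

Let $\mathfrak b$ be the Lie algebra of $B$. The span of $\mathrm{Ad}(G_0)\mathfrak b$ is an ideal containing $\mathfrak{gl}_d$. The bracket with the Euler field $\sum z_i\partial_i$ is invertible on all the other summands, so this ideal is $\mathfrak g$. Choose $g_1,\dots,g_n\in G_0$ with $\sum_j\mathrm{Ad}(g_j)\mathfrak b=\mathfrak g$. By density, choose words $\sigma_1,\dots,\sigma_n\in\Sigma$ such that each $\sigma_1\cdots\sigma_j$ is close to $g_j$.

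Vary the last $B$-letter of $\sigma_j$ in the word $\sigma_1\cdots\sigma_n$. In the right trivialization of the tangent bundle, this gives the directions $\mathrm{Ad}(\sigma_1\cdots\sigma_j)\mathfrak b$. So the word is a submersive function of its $B$-letters. Its values at nearby submersive points fill an open set $W\subset G_0$. Multiplying by an element of $\Sigma\cap W^{-1}$, we obtain a word $b_lhb_{l-1}\cdots hb_0$ that equals $e$ at a submersive point.

This word is the conjugate by $b_l$ of $hb_{l-1}\cdots h(b_0b_l)$. At the value $e$, varying the conjugating element contributes nothing to the differential. The lemma follows. ∎

There are finitely many orderings of the $\rho_i$ and finitely many standard elements. Let $l_0$ bound the corresponding lengths $l$, and put $N=2^{d+2}l_0$.

### 4.2. Proof of Proposition B

**Rounds.** Glue a nondegenerate connection $P_d\to P_0$ to homoclinic orbits of types $s_{d-1},\dots,s_1$. By Lemma 2 the result is a connection $P_d\to P_0$ of type $w=s_1\cdots s_{d-1}$, which is a $d$-cycle. Make $N$ such connections.

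Complete each of them by connections $P_0\to P_1\to\dots\to P_d$ of trivial type, with all the connections distinct. Call each such chain a *round*. In a round, denote the maps of Lemma 2 by
$$\hat T_j=m_jH_j,\qquad H_j(z)=z+O(|z|^2),\qquad j=0,\dots,d,$$
where $\hat T_j$ arrives at $P_j$. Then $m_0$ is monomial of type $w$, and $m_1,\dots,m_d$ are diagonal. Let $L_j$ be the diagonal matrix of $P_j$.

**Scales.** Put $\ell_j=(\log|\Lambda_i(P_j)|)_{i=1}^d$. By (A1) and Kronecker's theorem, the $\ell_j$ generate a dense subgroup of $\mathbb R^d$. Their positive combinations form an open convex cone, on which the sum of the coordinates takes both signs. So we can choose
$$v=\sum_j\theta_j\ell_j,\qquad\theta_j>0,$$
such that $\sum_iv_i=0$ and no nonempty proper subsum of the $v_i$ vanishes.

Since $w$ is a $d$-cycle, the equations
$$\rho_{w(i)}=\rho_i+v_{w(i)}\tag{2}$$
have a solution, and its coordinates are distinct. Let $\rho_p$ be the largest and $\rho_q$ the smallest. Add a constant to all coordinates so that $2\rho_p=\rho_q$. Then $\rho_p=\rho_q-\rho_p<0$. Put
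$$D_t=\mathrm{diag}(e^{t\rho_i}),\qquad\eta=e^{t\rho_p}.$$

Let $t\to\infty$ along a sequence on which every $t\theta_j$ is within $o(1)$ of an even integer. In each round we use even passage times
$$k_j=t\theta_j+2\chi_j+o(1).$$
The integers $\chi_j$ depend on the round but not on $t$. The matrices $\Xi=\exp\mathrm{diag}(\sum_j2\chi_j\ell_j)$ obtained in this way are dense among the positive diagonal matrices.

For each round, let $a$ be the coefficient of $z_p^2$ in the $q$-th component of $H_0$, and let $\kappa=\partial_p\det DH_0(0)$. Perturb the 2-jets once, before choosing $t$, so that all these numbers are nonzero.

**The limit of one round.** At the first connection of the round take $\beta=D_tcD_t^{-1}$, with $c\in B$. At the others take $\beta=\mathrm{Id}$. By the definition of $B$,
$$D_tcD_t^{-1}\to\mathrm{diag}(c_{11},\dots,c_{dd}).\tag{3}$$
The rescaled round is
$$R_t(c)=D_t^{-1}L_d^{k_d}\hat T_d\cdots L_0^{k_0}\hat T_0D_t\,c .$$
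Put $M_0=D_t$ and $M_{j+1}=L_j^{k_j}m_jM_j$. Then
$$R_t(c)=(D_t^{-1}M_{d+1})\,(M_d^{-1}H_dM_d)\cdots(M_0^{-1}H_0M_0)\,c .$$
By (2), $D_t^{-1}M_{d+1}\to\Xi m$, where $m=m_d\cdots m_0$.

Conjugation by $D_t$ multiplies the coefficient of $z^\alpha e_i$ by $e^{t(\alpha\cdot\rho-\rho_i)}$. For $|\alpha|\ge2$ we have
$$\alpha\cdot\rho-\rho_i\le2\rho_p-\rho_q=0,$$
with equality only for the monomial $z_p^2e_q$. Also $\eta^{-1}\log\det DH_0(D_tz)\to\kappa z_p$ as a jet. Hence
$$\Theta_\eta(M_0^{-1}H_0M_0)\to(S_a,\kappa z_p).$$

For $1\le j\le d$ the matrix $M_j$ is monomial. The entry in its $i$-th row has order $e^{t\rho_i^{(j)}}$, where
$$\rho_i^{(j)}=\rho_{w^{-1}(i)}+\sum_{j'<j}\theta_{j'}(\ell_{j'})_i .$$
All the $P_j$ have the same unstable dimension. So, for fixed $i$, this expression is strictly monotone in $j=0,\dots,d+1$. It runs from $\rho_{w^{-1}(i)}$ to $\rho_i$. Consequently $\rho_q<\rho_i^{(j)}<\rho_p$ for $1\le j\le d$. The preceding estimates become strict, and $\Theta_\eta(M_j^{-1}H_jM_j)\to e$.

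By (1), we can write $(mS_a,\kappa z_p)=\delta h\delta'$, with $h$ standard and $\delta,\delta'$ positive diagonal. We have proved that
$$\Theta_\eta(R_t(c))\to\Xi\,\delta h\delta'\,c,\tag{4}$$
uniformly for $c$ in compact subsets of $B$.

**Closing the orbit.** At least $l_0$ of the rounds have the same $h$. Take $l$ and $b^0$ from Lemma 5. Arrange $l$ of these rounds, indexed by $\iota \bmod l$, into a closed chain. For $c=(c_1,\dots,c_l)$, let $F_t(c)$ be the composition of the rescaled rounds. By (4),
$$\Theta_\eta(F_t(c))\to\Phi(c):=\gamma\,\Psi(b)\,\gamma^{-1},\qquad \gamma=\Xi_l\delta_l,\quad b_\iota=\delta_\iota'\,c_\iota\,\Xi_{\iota-1}\delta_{\iota-1}.$$

Fix $\varepsilon>0$. By density, choose the $\Xi_\iota$ so that the point $c^0$ corresponding to $b^0$ has all diagonal entries within $\varepsilon$ of $1$. Then $\Phi(c^0)=e$, and $\Phi$ is a submersion at $c^0$. Choose a small closed disc $\mathcal D$ centred at $c^0$ that $\Phi$ maps diffeomorphically onto a neighbourhood of $e$ in $G$.

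Let $\pi$ be a continuous retraction of a neighbourhood of the identity in $\mathcal J$ onto its intersection with $\mathcal J_c$. The continuous maps
$$(\pi\times\mathrm{id})\circ\Theta_\eta\circ F_t:\mathcal D\to G$$
converge uniformly to $\Phi$. By Brouwer degree, for large $t$ such a map takes the value $e$ at some $c\in\mathcal D$.

The vanishing of the second component says that the jet $F_t(c)$ lies in $\mathcal J_c$. The first component then gives $F_t(c)=\pi(F_t(c))=\mathrm{id}$.

By Lemma 2 and (3), $F_t(c)$ is affinely conjugate to the first-return germ of a periodic orbit of a perturbed map. The perturbation is arbitrarily $C^\infty$-small when $\varepsilon$ and $\mathcal D$ are small and $t$ is large. ∎

## 5. Proofs of the Theorem and the corollaries

We showed (a) ⇒ (a′) in §2.1.

**(a′) ⇒ (b).** Given a $C^r$ neighbourhood of $f$, choose a finite $\nu\ge2$ such that it contains all $C^r$ maps sufficiently $C^\nu$-close to $f$; for finite $r$, take $\nu=r$. Propositions A and B give a nearby $C^\infty$ map $g$ with a periodic orbit in $U$ whose first-return map is $F(z)=z+O(|z|^{\nu+1})$.

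Cut off $F^{-1}-\mathrm{id}$ to obtain a diffeomorphism $h$ that equals $F^{-1}$ for $|z|\le\varepsilon$ and the identity for $|z|\ge2\varepsilon$. Then $\|h-\mathrm{id}\|_{C^\nu}=O(\varepsilon)$, and $g\circ h$ has a periodic spot with orbit in $U$.

**(b) ⇒ (c).** Let $\mathcal V(\mathcal W,l)$ be the set of maps having $l$ renormalized iterates in $\mathcal W$ with disjoint tracks in $U$. This set is open. Applying (T) in $l$ disjoint charts inside a spot gives:

$(*)$ A map with a periodic spot whose orbit lies in $U$ belongs to the closure of every $\mathcal V(\mathcal W,l)$.

Next we construct a nonempty open set $\mathcal W_0\subset\mathcal E$ in which maps with a periodic spot are dense.

Take an orientation-preserving diffeomorphism $F$ of $S^d=\mathbb R^d\cup\{\infty\}$ with $F(\mathbb B)\subset\operatorname{int}\mathbb B$. Choose it to be equal near $0$ to a positive diagonal hyperbolic matrix $L$, with strictly decreasing entries and determinant $1$. Pick nonzero points $z^-\in W^u_{loc}$ and $z^+\in W^s_{loc}$. Let $h$ be a diffeomorphism supported in $\operatorname{int}\mathbb B$, away from $0$ and from the points $L^{-j}z^-$ and $L^jz^+$, $j\ge1$. Choose it so that $h(z^-)=z^+$ and $Dh(z^-)$ is a monomial matrix with positive determinant whose type is a $d$-cycle. Then $F\circ h$ has a homoclinic cycle satisfying (a′).

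Apply Proposition A with $U=\operatorname{int}\mathbb B$, and then (N). We obtain a nonempty open set $\mathcal N\subset\mathrm{Diff}^r(S^d)$ with these properties:

* every map in $\mathcal N$ sends $\mathbb B$ into its interior;
* the related saddles of (A3), and those with $J(P_0)<1<J(P_1)$, persist throughout $\mathcal N$;
* maps with a homoclinic tangency of $P_0$ are dense in $\mathcal N$.

Such a tangency lies in $\operatorname{int}\mathbb B$, because $W^u(P_0)$ does. Together with transverse connections to and from the saddles just listed, it forms a cycle satisfying (a′). By the implication already proved, maps with a periodic spot in $\operatorname{int}\mathbb B$ are dense in $\mathcal N$. The restrictions to $\mathbb B$ of the maps in $\mathcal N$ form the required open set $\mathcal W_0$.

Return to $M$ and put $\mathcal U=\mathcal V(\mathcal W_0,1)$. By (b) and $(*)$, $f\in\overline{\mathcal U}$. The balls of a track are disjoint. So every small perturbation of a renormalized iterate of $g$ is realized by a small perturbation of $g$ near $\psi(\mathbb B)$. Hence maps with a periodic spot whose orbit lies in $U$ are dense in $\mathcal U$.

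By $(*)$, each $\mathcal V(\mathcal W,l)\cap\mathcal U$ is open and dense in $\mathcal U$. Intersecting over all $l$ and a countable base of sets $\mathcal W$ gives (c).

**(c) ⇒ (a).** Suppose $K$ has a dominated splitting whose dominating bundle has dimension $i$. Cone fields persist. So, for small $U$ and $g$ near $f$, every periodic orbit of $g$ in $U$ satisfies $|\Lambda_i|>|\Lambda_{i+1}|$. But a map universal in $U$ has a periodic orbit in $U$ with a nonreal conjugate pair in these positions: approximate a hyperbolic linear map that has such a pair and no other eigenvalue of that modulus. This contradicts (c).

Suppose all $J(O_j)<1$. Then $|\det Df^n|<1$ on $K$ for some $n$, and this inequality persists near $K$ for nearby maps. So there are no sources in a small $U$, which again contradicts universality. If all $J(O_j)>1$, the same argument applies to sinks. ∎

**Proof of Corollary 1.** Rescale the map in (L) so that an absorbing domain of its attractor lies in $\operatorname{int}\mathbb B$. This gives a nonempty open subset of $\mathcal E$ whose members have a discrete Lorenz attractor. Inverses give such a set for repellers, and structural stability gives one for solenoids. For every $l$, a map universal in $U$ has $l$ disjoint copies of each of these objects in $U$. So it has infinitely many.

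In the cycles of [O1] and [O2] we have $u=1$, and the tangency blocks the index $1$. The plane $F_2^-$ is the tangent plane to the extended unstable manifold. The line $F_2^+$ is the tangent line to the strong stable leaf. So a non-simple connection is exactly a $2$-degenerate one, which covers Cases I–III of [O1]. In the remaining cases of [O2], a saddle has two stable multipliers of equal modulus, so $2$ is not a gap.

The Jacobian condition is assumed in both papers. Thus (a′) holds, and therefore so does (a). Condition (a) is invariant under $f\mapsto f^{-1}$. ∎

**Proof of Corollary 2.** Take $U=M$, and let $\mathcal U$ be the union of all the open sets given by (c). Enumerate the open dense subsets $\mathcal V(\mathcal W,l)\cap\mathcal U$ as $\mathcal V_1,\mathcal V_2,\dots$, with $\mathcal W$ in a countable base.

For $D$ in a countable base of the parameter ball, let $\mathcal A_{D,n}$ be the open set of families such that $f_\mu\in\mathcal V_n$ for some $\mu\in D$. A generic family lies on the boundary of none of these sets. Fix such a family.

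Suppose $\mu\in D$ and $f_\mu\in\overline{\mathcal U}=\overline{\mathcal V_n}$. Composing the whole family with one diffeomorphism close to the identity moves it into $\mathcal A_{D,n}$. So the family lies in the closure of $\mathcal A_{D,n}$, and hence in $\mathcal A_{D,n}$ itself.

Therefore each open set $\{\mu:f_\mu\in\mathcal V_n\}$ is dense in $\{\mu:f_\mu\in\overline{\mathcal U}\}$. The set $\Omega=\{\mu:f_\mu\in\mathcal U\}$ has the required properties. ∎

## References

[BB] A. Björner, F. Brenti, *Combinatorics of Coxeter Groups*, Springer, 2005.

[BD] C. Bonatti, L. J. Díaz, On maximal transitive sets of generic diffeomorphisms, *Publ. Math. IHÉS* 96 (2003).

[BDP] C. Bonatti, L. J. Díaz, E. Pujals, A $C^1$-generic dichotomy for diffeomorphisms, *Ann. of Math.* 158 (2003).

[BV] C. Bonatti, M. Viana, Lyapunov exponents with multiplicity 1 for deterministic products of matrices, *Ergodic Theory Dynam. Systems* 24 (2004).

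[CTZ] M. Capiński, D. Turaev, P. Zgliczyński, Computer assisted proof of the existence of the Lorenz attractor in the Shimizu–Morioka system, *Nonlinearity* 31 (2018).

[GGOT] S. Gonchenko, A. Gonchenko, I. Ovsyannikov, D. Turaev, Examples of Lorenz-like attractors in Hénon-like maps, *Math. Model. Nat. Phenom.* 8 (2013).

[GOST] S. Gonchenko, I. Ovsyannikov, C. Simó, D. Turaev, Three-dimensional Hénon-like maps and wild Lorenz-like attractors, *Int. J. Bifurcation Chaos* 15 (2005).

[GST] S. Gonchenko, L. Shilnikov, D. Turaev, On global bifurcations in three-dimensional diffeomorphisms leading to wild Lorenz-like attractors, *Regul. Chaotic Dyn.* 14 (2009).

[GT] S. Gonchenko, D. Turaev, On three types of dynamics, and the notion of attractor, arXiv:1705.04389.

[GTS1] S. Gonchenko, D. Turaev, L. Shilnikov, On the existence of Newhouse domains in a neighborhood of systems with a structurally unstable Poincaré homoclinic curve (the higher-dimensional case), *Russian Acad. Sci. Dokl. Math.* 47 (1993), 268–273.

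[GTS2] S. Gonchenko, D. Turaev, L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, *Nonlinearity* 20 (2007).

[M] D. Mints, High order homoclinic tangencies of corank 2, arXiv:2404.08989.

[MT] D. Mints, D. Turaev, High order tangencies, paratangencies, and universal dynamics, arXiv:2611.29561.

[N] S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, *Publ. Math. IHÉS* 50 (1979).

[O1] I. Ovsyannikov, On birth of discrete Lorenz attractors under bifurcations of 3D maps with nontransversal heteroclinic cycles, arXiv:1705.04621.

[O2] I. Ovsyannikov, Global and local bifurcations, three-dimensional Hénon maps and discrete Lorenz attractors, arXiv:2104.01262.

[PV] J. Palis, M. Viana, High dimension diffeomorphisms displaying infinitely many periodic attractors, *Ann. of Math.* 140 (1994).

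[R] N. Romero, Persistence of homoclinic tangencies in higher dimensions, *Ergodic Theory Dynam. Systems* 15 (1995).

[S] S. Sternberg, On the structure of local homeomorphisms of Euclidean $n$-space, II, *Amer. J. Math.* 80 (1958).

[T] D. Turaev, Maps close to identity and universal maps in the Newhouse domain, *Comm. Math. Phys.* 335 (2015); arXiv:1009.0858.
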